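# Classification of totally Anosov actions beyond the Cartan case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Katok–Spatzier conjecture for totally Anosov $\mathbb Z^k$-actions on arbitrary closed manifolds, with irreducibility understood as minimality of the strong foliations of singular elements. For affine actions this condition is equivalent to the absence of rank-one factors. We assume nothing about the dimensions of the coarse Lyapunov foliations, conformality, pinching, resonances or invariant measures. In particular, every totally nonsymplectic totally Anosov $\mathbb Z^k$-action is smoothly conjugate to an affine action on an infranilmanifold. For $\mathbb R^k$-actions, the same irreducibility condition gives a smooth bi-homogeneous model.

## 1. Introduction

The Katok–Spatzier conjecture predicts that irreducible Anosov actions of higher-rank abelian groups are smoothly conjugate to algebraic ones [KSp, Conjecture 1.1]. Throughout, manifolds are closed and connected, and actions are $C^\infty$.

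### Setting

A locally free action of $A=\mathbb R^k$ on $M$ is *totally Anosov* if its Anosov elements, those acting normally hyperbolically to the orbits, are dense in $A$. A $\mathbb Z^k$-action is totally Anosov if the directions of its Anosov diffeomorphisms are dense. All other notions are applied to $\mathbb Z^k$-actions through their suspensions.

A totally Anosov action has a coarse Lyapunov splitting
$$TM=\mathcal O\oplus\bigoplus_{\chi\in\Delta}E^\chi. \tag{1}$$
Here $\mathcal O$ is tangent to the orbits. The set $\Delta$ consists of finitely many nonzero linear functionals on $A$, no two positively proportional, and $a$ uniformly contracts $E^\chi$ exactly when $\chi(a)<0$. We assume $\Delta\ne\emptyset$.

The hyperplanes $\ker\chi$ are the *walls*. The components of the complement of their union are the *chambers*, and they consist of Anosov elements. For every $a\in A$, including those on walls, the bundles
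$$E^s_a=\bigoplus_{\chi(a)<0}E^\chi,\qquad E^u_a=\bigoplus_{\chi(a)>0}E^\chi$$
are tangent to foliations $W^s_a$ and $W^u_a$. The action is *Cartan* if every $E^\chi$ is a line bundle. It is *totally nonsymplectic* (TNS) if no two elements of $\Delta$ are negatively proportional.

**Definition.** The action is *wall-minimal* if every wall contains an element $a$ such that $A\cdot W^s_a(x)$ and $A\cdot W^u_a(x)$ are dense for every $x\in M$.

This is a qualitative, topological irreducibility condition. It forces $k\ge2$. It fails if the action factors onto an Anosov flow or diffeomorphism, as one sees from the preimage of a closed orbit.

### Results

**Theorem A.** *A totally Anosov $\mathbb Z^k$-action is wall-minimal if and only if it is $C^\infty$ conjugate to an affine action on an infranilmanifold without rank-one factors.*

**Corollary B.** *Every TNS totally Anosov $\mathbb Z^k$-action is $C^\infty$ conjugate to an affine action on an infranilmanifold.*

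Corollary B has no further hypothesis, not even transitivity.

**Theorem C.** *For a wall-minimal totally Anosov $\mathbb R^k$-action, all invariant measures have the same Lyapunov exponents, and the Oseledets splitting is $C^\infty$. A finite cover of the action is $C^\infty$ conjugate to an action by right translations on $\Gamma\backslash G/H$, where:*

- *$G$ is a connected Lie group;*
- *$H$ is a closed connected subgroup having a unipotent normal subgroup with compact quotient;*
- *$\Gamma$ is a discrete subgroup acting freely, properly and cocompactly on $G/H$;*
- *$\mathbb R^k$ acts through a homomorphism to the centralizer of $H$.*

Call an action preserving a smooth positive probability volume *exponentially mixing* if, for some $C,\eta>0$ and some $l$,
$$\Big|\int(\varphi\circ a)\psi-\int\varphi\int\psi\Big|\le Ce^{-\eta|a|}\|\varphi\|_{C^l}\|\psi\|_{C^l}$$
for all smooth $\varphi,\psi$ and all $a$ in the acting group.

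**Corollary D.** *An exponentially mixing totally Anosov action of $\mathbb Z^k$ or $\mathbb R^k$, $k\ge2$, is wall-minimal. Hence Theorem A or Theorem C applies to it.*

### Previous results

When $M$ is already known to be an infranilmanifold, the conjecture for $\mathbb Z^k$ was proved by Fisher, Kalinin and Spatzier [FKS] for totally Anosov actions. Rodriguez Hertz and Wang [RW] proved it assuming only one Anosov element. On arbitrary manifolds the best results have been the following.

- Kalinin and Spatzier [KSp] classified totally Cartan actions of rank at least three under strong transitivity assumptions. Spatzier and Vinhage [SV] classified all cone-transitive totally Cartan actions. Both works require $\dim E^\chi=1$.
- Kalinin and Sadovskaya [KSa1, KSa2] treated $\mathbb Z^k$-actions under quasiconformality or pinching, together with joint integrability or non-resonance.
- Damjanović and Xu [DX] studied TNS $\mathbb Z^k$-actions that have a fully supported ergodic measure and whose nontrivial elements are all Anosov. They proved constancy of exponents and constructed Hölder conformal flags. Their classification needs, in addition, joint integrability, non-resonance or Lyapunov pinching. Corollary B removes these conditions.
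- Damjanović, Spatzier, Vinhage and Xu [DSVX] classified $\mathbb R^k$-actions with higher-dimensional $E^\chi$, assuming invariant conformal structures on the Oseledets bundles. That assumption excludes Jordan blocks, which occur in algebraic examples.

Lee and Maldonado [LM] recently classified volume-preserving Anosov actions of higher-rank lattices. They use cocycle superrigidity, which is not available for abelian groups.

### What remains open

We do not show that the absence of smooth rank-one factors implies wall-minimality for a nonlinear action. Outside the TNS case, that implication is what separates Theorem A from the formulation of the totally Anosov conjecture in [SV].

In Theorem C we do not show that $H$ can always be taken compact. It can when each Oseledets bundle is conformal in the sense of §2.

Finally, we assume throughout that the action is totally Anosov. For $\mathbb R^k$ the conjecture is false without this assumption [V].

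### Method

There are two main new steps. In §3 we bound products of an arbitrary Hölder cocycle, with no bunching assumption, and deduce from wall-minimality that the exponents are constant. In §5 we prove that continuous invariant sections of natural bundles are smooth, even in the presence of resonances and Jordan blocks. This yields a smooth invariant connection, from which the classification follows in §6.

## 2. Preliminaries

We write $ax$ for the action, and $f^n$ for the element $nf$. We use the following known facts.

**(F1) Foliations** [KSp, KSa1, SV]. The splitting (1) is Hölder. Every finite intersection of bundles $E^s_a$, in particular every $E^\chi$, is tangent to an invariant foliation with smooth leaves. So is its sum with $\mathcal O$. Local leaves depend Hölder continuously on the base point in every $C^m$ topology.

No transitivity is needed for (1). The stable projections of commuting Anosov elements commute, and the $E^\chi$ are the pieces of the common refinement. The elements contracting one piece form an open convex cone whose union with its negative is dense, so this cone is a half-space.

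**(F2) Closing lemma** ([KtS1, Theorem 2.4], [SV]). Let $\mathcal C$ be a closed cone whose nonzero elements lie in one chamber. There are $C,\kappa>0$ with the following property. If $a\in\mathcal C$ is large and $\delta=d(ax,x)$ is small, then there are $q\in M$ with compact orbit and $b\in A$ such that
$$bq=q,\qquad |b-a|\le C\delta,\qquad d((ta)x,(ta)q)\le C\delta e^{-\kappa|a|\min(t,1-t)}\quad(0\le t\le1).$$
Consider now a cyclic chain of a fixed number of such long segments, with jumps at most $\delta$. Joining the segments by local product structure and then closing, we see that the chain is $O(\delta)$-shadowed by a closed one, with times changed by $O(\delta)$.

**(F3) Domination** [BGo]. Suppose the singular values of the $n$-th iterate of a continuous vector bundle automorphism over a compact base satisfy $\sigma_{d+1}/\sigma_d\le C\tau^n$ uniformly, with $\tau<1$. Then there is a dominated splitting whose dominating bundle has rank $d$. This splitting is unique, so commuting automorphisms preserve it. It is Hölder for a Hölder cocycle over a diffeomorphism.

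**(F4) Journé's lemma** [J]. A function that is uniformly smooth along two complementary continuous foliations with uniformly smooth leaves is smooth, with uniform bounds.

**(F5) Benoist–Labourie** [BL]. A transitive Anosov diffeomorphism with $C^\infty$ stable and unstable foliations that preserves a $C^\infty$ affine connection is $C^\infty$ conjugate to a hyperbolic infranilmanifold automorphism.

We also need the estimate
$$\|a|_{E^\chi}\|\le C_\varepsilon e^{\varepsilon|a|}\qquad(a\in\ker\chi,\ \varepsilon>0). \tag{2}$$
To prove it, fix $c$ with $\chi(c)<0$ and write $a=(a+\varepsilon'|a|c)-\varepsilon'|a|c$ with $\varepsilon'$ small. The first summand lies in a closed cone of contracting elements, so its norm on $E^\chi$ is bounded.

### Weights

An *$A$-bundle* is a Hölder vector bundle $V$ over $M$ with a Hölder lift of the action by linear maps. It has *weight* $\omega\in A^*$ if, for every $\varepsilon>0$,
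$$\|a|_{V_x}\|\le C_\varepsilon e^{\omega(a)+\varepsilon|a|}\qquad(a\in A,\ x\in M).$$
Applying this to $-a$ gives the matching lower bound. The bundle is *split* if it is a direct sum of invariant Hölder subbundles that have weights. It is *conformal* if it has a continuous Euclidean norm with $\|av\|=e^{\omega(a)}\|v\|$.

Tensor operations preserve splitness. Continuous equivariant maps respect weights. In particular, a continuous invariant section lies in the part of weight zero.

**Lemma 2.1.** *An $A$-bundle that has an invariant Hölder filtration with split quotients is split.*

*Proof.* Consider an extension $0\to V'\to V\to V''\to0$ with weights $\omega',\omega''$. If $\omega'=\omega''$, multiplying block triangular matrices shows that $V$ has this weight.

Otherwise choose $a$ with $\omega'(a)<\omega''(a)$. A large multiple of $a$ contracts the affine space of continuous complements to $V'$. The fixed complement is Hölder by the invariant section theorem, and $A$-invariant by uniqueness.

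These two cases allow us to reorder a filtration, group equal weights, and split it. ∎

**Lemma 2.2.** *Suppose the action is wall-minimal.*

*(a) There is an Anosov element $f$ such that all the sets $A\cdot W^s_f(x)$ and $A\cdot W^u_f(x)$ are dense.*

*(b) For every wall $L$ there are a compact set $K\subset A$ and a point $x_0$ such that $(L+K)x_0$ is dense.*

*Proof.* Let $a\in L$ be as in the definition. For (a), take $f$ close to $a$.

For (b), let $p$ have compact orbit, and choose a compact $K$ with $Kp'=Ap$ for all $p'\in Ap$. Let $U,U'$ be nonempty open sets. There are $p',p''\in Ap$ such that $U$ contains a point $y\in W^s_a(p')$ and $U'$ meets $W^u_a(p'')$. Choose $c_t\in K$ with $(ta+c_t)p'=p''$.

As $t\to\infty$, we have $(ta+c_t)y\to p''$. Moreover, $(ta+c_t)U$ contains a $W^u_a$-ball about this point whose radius tends to infinity. Hence $(L+K)U$ meets $U'$. Baire's theorem gives $x_0$. ∎

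## 3. Constancy of the exponents

For an $A$-bundle $B$ and a fixed Anosov element $f$, put
$$\Lambda(B)=\lim_{n\to\infty}\frac1n\log\sup_x\|f^n|_{B_x}\|,\qquad \Lambda(0)=-\infty .$$

**Proposition 3.1.** *If $\Lambda(\wedge^2B)<2\Lambda(B)$, then $\|f^n|_{B_x}\|\le Ce^{n\Lambda(B)}$ for all $x$ and all $n\ge0$.*

Bochi and Garibaldi [BGa] prove such bounds for irreducible cocycles under a bunching assumption. We have no bunching, and use the following elementary lemma in its place.

**Lemma 3.2.** *Let $g:\{0,\dots,N\}\to\mathbb R$ satisfy $g(t+1)\le g(t)+1$ and $g(N)-g(0)\ge5^r$. Then there are integers $t_1<\dots<t_{2^r}$ such that $g(t_{i+1})\ge g(t_i)+1$ and*
$$|g(s)-g(t_i)|\le25|s-t_i|\qquad(t_1\le s\le t_{2^r}).$$

*Proof.* Interpolate $g$ linearly. A *crossing* of $[u,v]$ is an interval on which $g$ starts at $u$, ends at $v$, and stays in $[u,v]$. Its *height* is $v-u$.

A crossing $I$ of $[u,u+5h]$ contains a crossing of $[u+h,u+2h]$ followed by a crossing of $[u+3h,u+4h]$. Since $g$ has slope at most $1$, both are at distance at least $h$ from $\partial I$.

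Start with a crossing of height $5^r$ and repeat this $r$ times. We obtain $2^r$ crossings of height $1$, ordered in both time and level, with level gaps at least $1$. Each has length at least $1$, so we can choose an integer $t$ in it.

Let $I_0\subset\dots\subset I_r$ be the crossings containing $t$, where $I_j$ has height $5^j$. For an integer $s\ne t$ in $I_r$, let $j$ be least with $s\in I_j$. Then $|g(s)-g(t)|\le5^j$. Also $|s-t|\ge5^{j-2}$. This is trivial for $j\le2$, and otherwise holds because $t\in I_{j-2}$ and $s\notin I_{j-1}$. ∎

*Proof of Proposition 3.1.* Let $\theta$ be a Hölder exponent of $B$, and let $\kappa$ be given by (F2). Choose $\varepsilon>0$ such that $200\varepsilon$ is smaller than both $2\Lambda(B)-\Lambda(\wedge^2B)$ and $\theta\kappa|f|$. Replace $f$ by a large multiple $Nf$, and put $\rho=e^{\varepsilon N}$. For the new $f$, write $\Lambda=\Lambda(B)$ and $T_x=e^{-\Lambda}f|_{B_x}$. Then
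$$\|T_x\|\le\rho,\qquad\|\wedge^2T_x\|\le\rho^{-200},\qquad e^{-\theta\kappa|f|}\le\rho^{-200}.$$
Constants below may depend on this $f$.

Suppose the iterates of $T$ are unbounded. Fix a small $\delta$ and a large $G$. Apply Lemma 3.2, with $r$ very large, to $g(t)=\log_\rho\|T^tv\|$ for a suitable vector $v$. Let $e_t=T^tv/\|T^tv\|$, and let $x_t$ be its base point.

The unit sphere bundle is compact. So two of the times given by the lemma, which we relabel $0$ and $n$, are such that $g(n)-g(0)\ge G$ and $e_n$ is $\delta$-close to $e_0$. Put $m(i)=\min(i,n-i)$. Using the lemma at the endpoint nearest to $i$ gives
$$|g(i)-g(l)|\le25\,(2m(i)+l-i)\qquad(0\le i\le l\le n). \tag{3}$$

Put $S_j=\rho^{g(j)-g(j+1)}T_{x_j}$. These maps are uniformly bounded. In the splittings $\mathbb Re_j\oplus e_j^\perp$ they have the form
$$S_j=\begin{pmatrix}1&\beta_j\\0&D_j\end{pmatrix},\qquad \|D_j\|\le\|\wedge^2S_j\|\le\rho^{-200+2g(j)-2g(j+1)} .$$
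By (3), $\|D_{l-1}\cdots D_i\|\le\rho^{100m(i)-150(l-i)}$. Summing over $l$ bounds the upper right block of a product, so
$$\|S_{j-1}\cdots S_i\|\le C\rho^{100m(i)}\qquad(0\le i\le j\le n). \tag{4}$$

Close the segment using (F2). This gives $q$ with $bq=q$, where $b=nf+b_0$ and $|b_0|\le C\delta$. Identify nearby fibers by Hölder trivializations. Then
$$S_j':=\rho^{g(j)-g(j+1)}T_{f^jq}=S_j+O(\delta^\theta\rho^{-200m(j)}).$$
Expand the product of the $S'_j$ and apply (4) between consecutive error terms. We obtain
$$\|S'_{n-1}\cdots S'_0-S_{n-1}\cdots S_0\|\le C\Big(\prod_{j<n}\big(1+C\delta^\theta\rho^{-200m(j)+100m(j+1)}\big)-1\Big)\le C'\delta^\theta .$$

Let $J:B_{x_n}\to B_{x_0}$ be an isometry close to the identity with $Je_n=e_0$. The map $JS_{n-1}\cdots S_0$ is bounded by (4). It has one eigenvalue $1$, and its other eigenvalues have modulus at most $\rho^{-2G}$. The map
$$Q=\rho^{g(0)-g(n)}e^{-n\Lambda}\,b|_{B_q}=b_0\circ S'_{n-1}\cdots S'_0$$
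differs from it by a quantity that tends to zero with $\delta$, uniformly in $n$. Thus $\operatorname{tr}Q\to1$ as $\delta\to0$ and $G\to\infty$.

On the other hand, $\|(\ell b)|_{B_q}\|\le e^{\ell n\Lambda+o(\ell)}C^\ell$ as $\ell\to\infty$, because $b_0$ is bounded. Hence $Q$ has spectral radius at most $C\rho^{-G}$, which tends to zero. This is a contradiction. ∎

**Proposition 3.3.** *If the action is wall-minimal, then $TM$ is split. The weights in $E^\chi$ are positive multiples of $\chi$.*

*Proof.* Let $L=\ker\chi$, and let $a\in L$ be given by wall-minimality. Choose an Anosov element $f$ close to $a$, so that $f$ expands $W^u_a$. Let $V\subset E^\chi$ be a nonzero invariant Hölder subbundle. We prove by induction on its rank that $V$ is split.

Put $\Lambda_j=\Lambda(\wedge^jV)$, so that $\Lambda_j\le j\Lambda_1$. Let $d$ be the largest index with $\Lambda_d=d\Lambda_1$, and put $B=\wedge^dV$. Singular values give
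$$\Lambda(\wedge^2B)\le\Lambda_{d-1}+\Lambda_{d+1}<2\Lambda_d .$$
Consider the subadditive cocycle $F_n(x)=\log\|f^n|_{B_x}\|-n\Lambda_d$. Proposition 3.1 gives $F_n\le C_0$ for all $n\ge 0$. Subadditivity gives $\max_xF_n(x)\ge0$.

*Step 1: $F_n$ is almost constant along $W^u_a$.* Write $D(x,R)$ for the closed ball of radius $R$ in $W^u_a(x)$. We claim that, for fixed $R$,
$$F_n(y)=F_n(x)+o(n)\quad\text{uniformly for }x\in M,\ y\in D(x,R). \tag{5}$$
Commutativity gives $f^n|_{B_{bx}}=b\circ f^n|_{B_x}\circ b^{-1}$. So $F_n(bx)-F_n(x)$ is $O(1)$ for bounded $b$. By (2), it is $o(n)$ for $b\in L$ with $|b|=O(n)$.

By Hölder continuity there is $K_1$ such that $d(x',y')\le e^{-K_1n}$ implies $|F_n(x')-F_n(y')|\le1$. For a sufficiently large constant $K_2$, the element $b=-K_2na$ brings $x$ and $y$ this close. This proves (5).

*Step 2: $F_m\ge-C_0-1$ everywhere, for every $m$.* This is a subordination argument, as in [Mo]. Suppose that $U=\{F_m<-C_0-1\}$ is nonempty.

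By wall-minimality and compactness, there are a finite set $\Phi\subset A$ and $R,r>0$ with the following property. Every $D(z,R)$ contains a ball $D(w,r)$ such that $cD(w,r)\subset U$ for some $c\in\Phi$. Choose $\ell\ge m$ such that $f^\ell D(w,r)\supset D(f^\ell w,R)$ for all $w$. Taking nested preimages of these balls, we find in every $D(x,R)$ a point $y$, and elements $c_j\in\Phi$, with
$$c_jf^{j\ell}y\in U\qquad(j\ge0).$$

Take $n=N\ell$, choose $x$ with $F_n(x)\ge0$, and let $y$ be as above. Some $c\in\Phi$ occurs at least $N/|\Phi|$ times among $c_0,\dots,c_{N-1}$. Cut the orbit of $cy$ into the corresponding blocks of length $m$ and the gaps between them. Each block contributes less than $-C_0-1$, and each gap at most $C_0$. Therefore
$$F_n(cy)\le C_0-N/|\Phi|.$$
But (5) gives $F_n(cy)\ge-o(n)$. This is a contradiction for large $N$.

*Step 3: splitting.* The singular values of $f^n|_{V_x}$ now satisfy, uniformly in $x$,
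$$\sigma_1\cdots\sigma_d=e^{nd\Lambda_1+O(1)},\qquad\sigma_1\le e^{n\Lambda_1+o(n)}.$$
Hence $\sigma_i=e^{n\Lambda_1+o(n)}$ for $i\le d$. If $d<\operatorname{rank}V$, then also $\sigma_{d+1}\le e^{n(\Lambda_{d+1}-\Lambda_d)+o(n)}$, and $\Lambda_{d+1}-\Lambda_d<\Lambda_1$.

By (F3), there is an $A$-invariant Hölder splitting $V=V'\oplus V''$ with $\operatorname{rank}V'=d$, such that all singular values on $V'$ are $e^{n\Lambda_1+o(n)}$. Since $A=L\oplus\mathbb Rf$, estimate (2) shows that $V'$ has a weight vanishing on $L$. This weight is negative where $\chi$ is, so it is a positive multiple of $\chi$. Apply the induction hypothesis to $V''$. ∎

## 4. Conformal flags

In §§4 and 5 the action is wall-minimal. The next proposition is a version for actions of the continuous amenable reduction of Kalinin and Sadovskaya [KSa3]; compare [DX] and [BGa].

**Proposition 4.1.** *An $A$-bundle $V$ with a weight has an invariant Hölder flag with conformal quotients.*

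*Proof.* Twisting by a character, we may assume that the weight is $0$. By induction on the rank, it suffices to find a nonzero invariant Hölder section $s$ of $\operatorname{Sym}^2V$ that is positive semidefinite and has constant rank. Its image is then a subbundle with an invariant metric.

Take $f$ from Lemma 2.2(a). Since $V$ has subexponential growth, it has the standard stable and unstable holonomies $h^s_{xy},h^u_{xy}:V_x\to V_y$ along $W^s_f$ and $W^u_f$ [KSa3, Proposition 4.2]. They are $A$-equivariant by uniqueness. On local leaves they differ from the identity by $O(d(x,y)^\theta)$.

Fix $p$ with compact orbit. For $z\in W^u_f(p)$ and $c\in A$ with $cz\in W^s_f(p)$, put
$$\psi(z,c)=h^s_{cz,p}\circ c\circ h^u_{p,z}\in GL(V_p).$$
Let $\Sigma$ be the semigroup generated by these maps. Taking $z=p$ shows that $\Sigma$ contains the action of the stabilizer of $p$.

*All eigenvalues of elements of $\Sigma$ have modulus one.* Choose $b$ in the chamber of $f$ with $bp=p$, and put $P=b|_{V_p}$. Given $\psi_i=\psi(z_i,c_i)$ for $1\le i\le m$, put
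$$\Psi_n=(P^n\psi_mP^n)\cdots(P^n\psi_1P^n).$$
The orbit segment from $(-nb)z_i$ to $(nb+c_i)z_i$ begins and ends exponentially close to $p$. Its linear map is $P^n\psi_iP^n$, up to holonomies exponentially close to the identity.

Close this chain of $m$ segments using (F2). All partial products have norm $e^{o(n)}$. A telescoping sum therefore shows that the return map of the closed chain differs from $\Psi_n$ by an exponentially small amount. The eigenvalues of any return map have modulus one, since the weight is $0$. It follows that $|\det\Psi_0|=1$ and
$$|\operatorname{tr}\Psi_n|\le\operatorname{rank}V+o(1).$$

Now $\operatorname{tr}\Psi_n=\sum_jp_j(n)\zeta_j^n$, with polynomials $p_j$ and distinct $\zeta_j$ of modulus one. Boundedness forces the $p_j$ to be constant. By recurrence of $(\zeta_j^n)_j$, we get $|\operatorname{tr}\Psi_0|\le\operatorname{rank}V$. The same bound holds for all powers of $\Psi_0$, so its spectral radius is at most one. Together with $|\det\Psi_0|=1$, this proves the assertion.

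*An invariant tensor at $p$.* Restrict $\Sigma$ to a minimal nonzero invariant subspace. The algebra it spans there is simple, so the trace form on this algebra is nondegenerate. As traces are bounded on $\Sigma$, the restricted semigroup is bounded. Its determinants have modulus one, so its closure is a compact group. An invariant inner product on this subspace gives, by duality, a nonzero $\Sigma$-invariant positive semidefinite $s_p\in\operatorname{Sym}^2V_p$.

*Extension to $M$.* Transport $s_p$ over $A\cdot W^u_f(p)$ using $h^u$ and the action. Transport it over $A\cdot W^s_f(p)$ using $h^s$ and the action. Invariance under $\Sigma$ says that both transports are well defined and agree on the intersection $Y$ of these two sets. Call the resulting section $s$. The set $Y$ is dense, by Lemma 2.2(a) and local product structure.

Nearby points $x,y\in Y$ are joined within $Y$ by a short unstable leg, a short orbit leg and a short stable leg. Hence $s(y)$ is the image of $s(x)$ under a linear map $\mathrm{Id}+O(d(x,y)^\theta)$. So $s$ extends to a Hölder invariant section on $M$. Its rank is locally constant, hence constant. ∎

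## 5. Invariant sections are smooth

**Theorem 5.1.** *Every continuous invariant section $\sigma$ of a smooth split $A$-bundle $V$ is $C^\infty$.*

Katok and Spatzier [KtS2] used isometric returns along a wall to produce symmetries of a leaf. With Jordan blocks, the returns are unbounded. We therefore use returns on only one central quotient of a nilpotent group at a time, and we apply them to finite-dimensional spaces of functions instead of individual functions.

Fix $\chi\in\Delta$. Write $E=E^\chi$ and $L=\ker\chi$, and let $W$ be the foliation tangent to $E$. Choose $f$ with $\|f|_E\|\le e^{-\kappa}<1$. Let $D(x)$ be the closed ball of a fixed small radius in $W(x)$.

### 5.1. Polynomial sections

This subsection gives a linear version of non-stationary normal forms [GK].

Let $F$ be either $E$ or a smooth split $A$-bundle. Let $\mathcal P^c_x(F)$ be the space of smooth sections $s$ of $F$ over $W(x)$ such that
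$$\limsup_{n\to\infty}\frac1n\log\|f^n_*s\|_{C^l(D(f^nx))}\le c\qquad\text{for every }l.$$
Because $f$ contracts $W$, this space does not depend on the radius of the balls or on the point $x$ within its leaf. Also $a_*\mathcal P^c_x(F)=\mathcal P^c_{ax}(F)$ for all $a\in A$.

By (F1), the leafwise $m$-jets of sections of $F$ form an $A$-bundle $J^m$. It has a filtration with quotients $\operatorname{Sym}^jE^*\otimes F$, so it is split by Lemma 2.1. Let $J^{m,c}$ be the sum of its weight subbundles with $\omega(f)\le c$.

**Lemma 5.2.** *Given $c$, for all large $m$ the jet map $\mathcal P^c_x(F)\to J^{m,c}_x$ is an isomorphism. The section with jet $\xi$ depends continuously on $\xi\in J^{m,c}$, in the $C^\infty$ topology on compact parts of leaves.*

*Proof.* Every leafwise derivative of $f^n$ of positive order is $O(e^{-\kappa n})$. Every leafwise derivative of $(f^n|_F)^{-1}$ is $O(e^{K_0n})$, with $K_0$ independent of the order. Suppose $l>m$ and $s$ has zero $m$-jet at $f^nx$. Taylor's formula and the chain rule give
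$$\|f^{-n}_*s\|_{C^l(D(x))}\le C_le^{(K_0-\kappa(m+1))n}\|s\|_{C^l(D(f^nx))}. \tag{6}$$
Take $m$ with $\kappa(m+1)>K_0+c$.

The jet of any $s\in\mathcal P_x^c(F)$ lies in $J_x^{m,c}$, by its growth rate. If this jet is zero, (6) shows that $s=0$ on $D(x)$. Likewise $s=0$ on each $f^{-n}D(f^nx)$, and these sets exhaust the leaf. So the jet map is injective.

For surjectivity, choose a continuous, fiberwise linear assignment $\xi\mapsto\operatorname{ext}\xi$ of smooth local sections with prescribed jets. For $\xi\in J^{m,c}_x$, put
$$s_\xi=\lim_{n\to\infty}f_*^{-n}\operatorname{ext}(f^n\xi).$$
The section $f_*^{-1}\operatorname{ext}(f^{n+1}\xi)-\operatorname{ext}(f^n\xi)$ has zero $m$-jet and $C^l$ norm $O(e^{(c+\varepsilon)n}|\xi|)$. By (6), the limit exists in every $C^l(D(x))$, uniformly for bounded $\xi$.

The limit has jet $\xi$ and satisfies $\|s_\xi\|_{C^l}\le C_l|\xi|$ and $f_*^{-1}s_{f\xi}=s_\xi$. The last identity extends $s_\xi$ to the whole leaf. The bound then shows that it belongs to $\mathcal P_x^c(F)$. ∎

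### 5.2. A nilpotent group acting on each leaf

Choose $c<0$ larger than $\omega(f)$ for every weight $\omega$ of $E$, and put $\mathfrak n_x=\mathcal P^c_x(E)$. By Lemma 5.2, $\mathfrak n$ is a split $A$-bundle. Its weights are nonzero multiples of $\chi$, and evaluation $\mathfrak n_x\to E_x$ is onto.

The bracket of vector fields satisfies
$$[\mathcal P_x^{c'}(E),\mathcal P_x^{c''}(E)]\subset\mathcal P_x^{c'+c''}(E),$$
and $\mathcal P_x^{c'}(E)=0$ for very negative $c'$. So $\mathfrak n_x$ is a nilpotent Lie algebra.

Its vector fields are complete. Indeed, for $v\in\mathfrak n_x$ and $y\in W(x)$, the field $f^n_*v$ tends to zero on $D(f^ny)$. Its integral curve through $f^ny$ therefore exists for arbitrarily long times when $n$ is large.

Hence the corresponding simply connected group $N_x$ acts transitively on $W(x)$. We write the action on the left, and identify $N_x$ with $\mathfrak n_x$ by the exponential map. The group depends only on the leaf. Its multiplication and its action depend continuously on $x$.

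Refine the filtration of $\mathfrak n$ by the $\mathcal P^{c'}(E)$, $c'\le c$, using Proposition 4.1 on each quotient. This gives invariant Hölder subbundles
$$0=\mathfrak n^0\subset\mathfrak n^1\subset\dots\subset\mathfrak n^r=\mathfrak n,\qquad[\mathfrak n,\mathfrak n^j]\subset\mathfrak n^{j-1},$$
with conformal quotients $\mathfrak n^j/\mathfrak n^{j-1}$.

These subspaces also depend only on the leaf. To see this, let $Q$ be a quotient of the unrefined filtration, so that $Q_x=Q_y$ for $y\in W(x)$. Let $Q'\subset Q$ be an invariant Hölder subbundle. The angle between $Q'_{f^nx}$ and $Q'_{f^ny}$ is exponentially small. Since $Q$ has a single weight, $f^{-n}$ distorts angles by at most $e^{o(n)}$. Thus $Q'_x=Q'_y$.

Write $N^j_x$ for the normal subgroup with Lie algebra $\mathfrak n^j_x$.

### 5.3. Invariant families of functions

Take $K$ and $x_0$ from Lemma 2.2(b), and let $X=A\cdot W(x_0)$. This is a dense subset of $M$, and we give it the subspace topology.

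A *family* assigns to each $x\in X$ a finite-dimensional space $\mathcal U_x$ of continuous functions on $N_x$, such that:

1. $\mathcal U_{ax}=\{u\circ a_*^{-1}:u\in\mathcal U_x\}$ for $a\in A$;
2. $\mathcal U_{nx}=\{g\mapsto u(gn):u\in\mathcal U_x\}$ for $n\in N_x$;
3. every $u\in\mathcal U_x$ extends to a local section $x'\mapsto u_{x'}\in\mathcal U_{x'}$ over $X$ that is continuous for locally uniform convergence on the fibers of $\mathfrak n$.

By conditions 1 and 2, the dimension of $\mathcal U_x$ is constant on $X$. So a family is a continuous vector bundle over $X$. We use three constructions.

- A sum of two families is a family.
- The $N^j$-invariant functions in a family form a family. They form a closed subset of the bundle, with linear fibers of constant dimension, and hence a continuous subbundle.
- The right translates of the polynomials of degree at most $d$ on $N_x$ span a family $\operatorname{Pol}^d$. It consists of polynomials of bounded degree, because $N_x$ is nilpotent.

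**Proposition 5.3.** *Every family consists of polynomials of bounded degree.*

*Proof.* We prove, by downward induction on $j$, that every family of $N^j$-invariant functions consists of polynomials. The degree bound on $X$ then follows from conditions 1 and 2. For $j=r$ the functions are constant.

Assume the assertion for $j$, and let $\mathcal U$ be a family of $N^{j-1}$-invariant functions. Put
$$T_x=N^j_x/N^{j-1}_x=\mathfrak n^j_x/\mathfrak n^{j-1}_x.$$
This is a central vector subgroup of $N_x/N_x^{j-1}$. The bundle $T$ is conformal, and its weight $\omega$ is nonzero and vanishes on $L$. Let $R_x$ be the space of functions on $T_x$ obtained by restricting $\mathcal U_x$. Put $R=R_{x_0}$.

*Step 1: comparison with $x_0$.* Given $y\in X$, choose $a_i\in L+K$ with $a_ix_0\to y$. The maps $a_i:T_{x_0}\to T_{a_ix_0}$ are similarities with ratios in the compact set $e^{\omega(K)}$. A subsequence converges to a similarity $S_y:T_{x_0}\to T_y$ with ratio in this set.

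By condition 3, each $u\in R_y$ is a limit of functions $u_i\in R_{a_ix_0}$. By condition 1, $u_i\circ a_i\in R$. Since $R$ is finite-dimensional, it is closed. Therefore
$$R_y\circ S_y\subset R. \tag{7}$$

*Step 2: $R$ consists of smooth functions.* Given $t\in T_{x_0}$, choose $n\in N^j_{x_0}$ representing $t$, and put $y=nx_0$. Then $T_y=T_{x_0}$, and $R_y$ is the translate of $R$ by $t$. By (7), the affine map $v\mapsto S_yv+t$ preserves $R$.

Thus the stabilizer $\mathcal G$ of $R$ in the affine group of $T_{x_0}$ acts transitively. It is a closed subgroup, hence a Lie group. Its representation on $R$ is continuous and finite-dimensional, hence smooth. So for $u\in R$, the function $\gamma\mapsto u(\gamma(0))$ is smooth on $\mathcal G$. The orbit map $\gamma\mapsto\gamma(0)$ is a surjective submersion, so $u$ is smooth.

*Step 3: $R$ consists of polynomials.* Apply (7) to $y=bx_0$ with $\omega(b)$ large. It shows that $Q=b^{-1}S_y$ preserves $R$, and $Q$ is a linear contraction. For $u\in R$, write $u=u_n\circ Q^n$ with $u_n\in R$. In a fixed norm on $R$ we have $\|u_n\|\le C^n\|u\|$. Hence, on any fixed ball,
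$$|D^mu|\le C_mC^n\|Q\|^{mn}\|u\|.$$
When $C\|Q\|^m<1$, letting $n\to\infty$ gives $D^mu=0$.

By (7) and condition 2, there is therefore a $D$ such that $t\mapsto u(tg)$ is a polynomial of degree at most $D$ on $T_x$, for all $x\in X$, $u\in\mathcal U_x$ and $g\in N_x$.

*Step 4: induction on $D$.* If $D=0$, the functions are $N^j$-invariant and the hypothesis for $j$ applies. Otherwise, for $t\in T_x$ put
$$\partial_tu(g)=\frac d{d\tau}\Big|_{\tau=0}u(\exp(\tau t)g).$$
By polynomial interpolation, this is a fixed linear combination of the values $u(\exp(it)g)$, $0\le i\le D$. So it is continuous in all variables. The functions $\partial_tu$ span a family of $N^{j-1}$-invariant functions of degree at most $D-1$ along $T$. By induction on $D$, they are polynomials on $N_x$.

Choose a linear complement $\mathfrak q$ to $\mathfrak n^j_x$ in $\mathfrak n_x$. The map $(v,w)\mapsto\exp v\exp w$ from $\mathfrak n_x^j\times\mathfrak q$ to $N_x$ is polynomial, with polynomial inverse. Define
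$$p(\exp v\exp w)=u(\exp v\exp w)-u(\exp w)=\int_0^1\partial_{\bar v}u(\exp(\tau v)\exp w)\,d\tau,$$
where $\bar v$ is the class of $v$ in $T_x$. Since $\partial_tu$ is linear in $t$, the function $p$ is a polynomial.

The function $u-p$ is $N^j_x$-invariant. For large $d$, it belongs to the family of $N^j$-invariant functions in $\mathcal U+\operatorname{Pol}^d$. By the hypothesis for $j$ it is a polynomial, and so is $u$. ∎

### 5.4. Proof of Theorem 5.1

Choose $c$ so large that evaluation $\mathcal P_x^c(V^*)\to V_x^*$ is onto. Consider the functions
$$g\longmapsto\langle s,\sigma\rangle(gx),\qquad g\in N_x,\quad s\in\mathcal P^c_x(V^*).$$
They depend continuously on $(x,s)$ over all of $M$, and over $X$ they form a family. By Proposition 5.3 and the density of $X$, they are polynomials of bounded degree for every $x\in M$. Their coefficients are continuous in $(x,s)$.

Locally choose a continuous subbundle $\mathfrak m\subset\mathfrak n$ that evaluation maps isomorphically onto $E$. The maps $v\mapsto\exp(v)x$, for small $v\in\mathfrak m_x$, are leaf charts depending continuously on $x$ in the $C^\infty$ topology. In these charts, and in frames taken from $\mathcal P^c(V^*)$, the coordinates of $\sigma$ are the polynomials above. Hence $\sigma$ is uniformly smooth along $W$. This holds for every $\chi$. By invariance, $\sigma$ is also uniformly smooth along the orbits.

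Now let $f$ be any Anosov element. Join it to the chamber of $-f$ by a line segment that crosses the walls one at a time. As $b$ moves along this segment, the bundles $E^s_f\cap E^s_b$ decrease to zero, losing one $E^\chi$ at each step. Applying (F4) successively within the leaves of these bundles shows that $\sigma$ is uniformly smooth along $W^s_f$. The same holds along $W^u_f$. Two more applications of (F4), adding first the orbits and then $W^u_f$, show that $\sigma$ is smooth on $M$. ∎

## 6. The classification

### The invariant connection

Assume the action is wall-minimal. By Proposition 3.3,
$$TM=\mathcal O\oplus\bigoplus_{\omega\ne0}E_\omega,$$
where $E_\omega$ has weight $\omega$. This is the Oseledets splitting of every invariant measure.

In any smooth split bundle $V$, the projections onto the weight subbundles are continuous invariant sections of $\operatorname{End}V$. They are smooth by Theorem 5.1. In particular, the $E_\omega$ are smooth.

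Let $X_a$ be the vector field generating the flow of $a\in A$, and let $\mathcal L_a$ be the corresponding Lie derivative.

**Lemma 6.1.** *A smooth $A$-bundle $V$ of weight $\omega$ has a smooth invariant connection with $\nabla_{X_a}=\mathcal L_a+\omega(a)$.*

*Proof.* The bundle of $1$-jets fits into the exact sequence
$$0\to T^*M\otimes V\to J^1V\to V\to0.$$
It is smooth and split, so its weight-$\omega$ subbundle $J_\omega$ is smooth. The weight-zero part of $T^*M$ is $\mathcal O^*$. Hence $J_\omega$ is an extension of $V$ by $\mathcal O^*\otimes V$.

The equivariant map $j^1s\mapsto\big(a\mapsto\mathcal L_as+\omega(a)s\big)$ restricts to the identity on $\mathcal O^*\otimes V$. Its kernel in $J_\omega$ is therefore a smooth invariant complement to $T^*M\otimes V$ in $J^1V$. This complement is the required connection. ∎

The direct sum of these connections is a smooth invariant affine connection $\nabla$ on $M$.

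### Proof of Theorem A

Suppose a $\mathbb Z^k$-action on $M$ is wall-minimal, and apply the preceding discussion to its suspension. The tangent bundle of the fiber $M$ is $\bigoplus_{\omega\ne0}E_\omega$. So the action on $M$ preserves a smooth affine connection, and its Anosov elements have smooth stable and unstable bundles.

Choose $f\in\mathbb Z^k$ in the chamber given by Lemma 2.2(a). The union of the attractors of $f$ is closed, $\mathbb Z^k$-invariant and saturated by $W^u_f$. Hence it is $M$, and $f$ is transitive. By (F5), $f$ is smoothly conjugate to a hyperbolic infranilmanifold automorphism. Homeomorphisms commuting with such an automorphism are affine (see [KSa1, §2.3] or [RW, §2.2]). So the same conjugacy makes the whole action affine.

It remains to show that an affine Anosov action is wall-minimal exactly when it has no rank-one factor. Pass to a finite-index subgroup acting by automorphisms of a nilmanifold cover. As in [RW], a rank-one factor is a nontrivial algebraic quotient on which the action is virtually cyclic.

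If such a factor exists, its exponents have a common kernel, which is a wall $L$. For $a\in L$, the leaves of $W^u_a$ lie in the fibers of the factor. The fiber over the identity is a proper closed invariant submanifold, so wall-minimality fails.

Conversely, suppose there is no such factor. Take $a$ on a wall $L$ and on no other wall. In the maximal torus quotient, the closure of the unstable subgroup of $a$ is an invariant subtorus. Let $Y$ be the quotient by this subtorus. No exponent of $Y$ is positive at $a$, and the exponents sum to zero. So all of them vanish at $a$, and hence on $L$.

Suppose $Y$ is nontrivial. On an irreducible nontrivial quotient of $Y$, the group acts by units of a number field whose logarithmic images lie on a line. By Dirichlet's unit theorem this action is virtually cyclic, contrary to assumption. So $Y$ is trivial. By Green's criterion [AGH], the unstable subgroup of $a$ acts minimally on the nilmanifold. The same argument applies to $-a$. ∎

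### Proof of Theorem C

The first assertion has already been proved.

*Invariant tensors are parallel.* A smooth invariant section $\tau$ of a tensor bundle has weight zero. The section $\nabla\tau$ is also invariant, so its components along the $E_\omega$, $\omega\ne0$, vanish. Moreover $\nabla_{X_a}\tau=\mathcal L_a\tau=0$. Hence $\tau$ is parallel. In particular, the fields $X_a$, the torsion and the curvature are parallel.

The same argument applies after twisting by a character. So the section $s$ constructed in Proposition 4.1 for $E_\omega$ is smooth, by Theorem 5.1, and parallel. Passing to the quotient by its image and repeating, we get a parallel flag in each $E_\omega$, with parallel metrics on the quotients.

*The frame bundle.* Fix $p\in M$. Let $H'\subset GL(T_pM)$ be the group preserving the $X_a$, the torsion, the curvature, the $E_\omega$, their flags and the quotient metrics. It is a real algebraic group having a unipotent normal subgroup with compact quotient. It is compact if the flags have length one. Let $H$ be its identity component.

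The linear maps $T_pM\to T_xM$ that preserve all these structures form a principal $H'$-bundle, invariant under parallel transport. Let $P$ be a connected component of this bundle. Then $P/H$ is a finite cover of $M$.

*The group.* On $P$, consider the fundamental vertical fields and the standard horizontal fields $\mathsf B(v)$, $v\in T_pM$. Torsion and curvature have constant components on $P$. By the structure equations, these fields span a finite-dimensional Lie algebra $\mathfrak g$ that trivializes $TP$.

The vertical fields are complete. So are the $\mathsf B(v)$ with $v\in\mathcal O_p$, which are horizontal lifts of the $X_a$. The same holds for $v\in(E_\omega)_p$. Indeed, the action is affine and makes any vector of $E_\omega$ arbitrarily short, so geodesics tangent to $E_\omega$ are defined for all time.

Palais's theorem [Pa] states that a finite-dimensional Lie algebra generated by complete vector fields integrates to a Lie transformation group. We obtain a connected group $G\supset H$ acting on $P$ on the right. Its orbits are open, so $P=\Gamma\backslash G$ with $\Gamma$ discrete.

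The group $H$ acts freely and properly on $P$ with compact quotient. Hence $H$ is closed in $G$, and $\Gamma$ acts freely, properly and cocompactly on $G/H$. Finally, the horizontal lifts of the $X_a$ commute with $H$. They also commute with one another, because the operators $\mathcal L_a+\omega(a)$ do. They induce the lifted action on $P/H=\Gamma\backslash G/H$. ∎

## 7. The corollaries

### Proof of Corollary B

We first prove transitivity. The periodic points of any Anosov element are exactly the points with finite $\mathbb Z^k$-orbit. So all Anosov elements have the same nonwandering set $\Omega$.

For an Anosov element $f$, the set
$$\Omega^u(f)=\{x\in\Omega:W_f^u(x)\subset\Omega\}$$
is the union of its attractors [Bow]. It is $\mathbb Z^k$-invariant, and open and closed in $\Omega$. Its basin $W^s_f(\Omega^u(f))$ is dense in $M$.

Let $f,f'$ lie in adjacent chambers. By TNS, exactly one $\chi$ changes sign between them. So we may assume $W^u_f\subset W^u_{f'}$ and $W^s_{f'}\subset W^s_f$. Then $\Omega^u(f')\subset\Omega^u(f)$. The $f$-basin of $\Omega^u(f')$ contains its $f'$-basin, so it is dense. Any other attractor of $f$ would have an open basin disjoint from it. Hence $\Omega^u(f')=\Omega^u(f)$.

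Crossing the walls one at a time gives $\Omega^u(f)=\Omega^u(-f)$. This set is closed and saturated by both foliations, so it is $M$. Thus every Anosov element is transitive, and its stable and unstable foliations are minimal.

Now take $a\in\ker\chi$ on no other wall. By TNS, $W^u_a$ is the unstable foliation of one adjacent chamber, and $W^s_a$ is the stable foliation of the other. So the action is wall-minimal, and Theorem A applies. ∎

### Proof of Corollary D

Let $a\ne0$ lie on a wall, let $x\in M$, and let $U$ be a nonempty open set. Choose a nonempty open $U'$ with closure in $U$. Choose elements $b_t$ of the acting group at bounded distance from $ta$.

Put $r=e^{-\eta't}$, with $\eta'>0$ small. Apply exponential mixing to bump functions on $B(x,r)$ and on $U'$. For large $t$, it gives a point $z\in B(x,r)$ with $b_tz\in U'$.

By local product structure, $z$ is joined to a point $x'\in W^u_a(x)$ by a path of length $O(r)$ tangent to $\mathcal O\oplus\bigoplus_{\chi(a)\le0}E^\chi$. By (2), $b_t$ stretches this path by at most $e^{o(t)}$. Hence $b_tx'\in U$ for large $t$, and so $A\cdot W^u_a(x)$ is dense. The same argument applies to $-a$. ∎
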